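\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\BWT}{\mathrm{BWT}}
\newcommand{\PLCP}{\mathrm{PLCP}}
\newcommand{\SPLCP}{\mathrm{PLCP_{succ}}}
\newcommand{\lcp}{\mathrm{lcp}}
\newcommand{\per}{\mathrm{per}}

\title{Faster Construction of Compressed Indexes\\
  for Repetitive and Arbitrary Texts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Consider a packed text of length $n$ over an alphabet of size
  $\sigma$ whose Burrows--Wheeler transform (BWT) has $r$ runs. We
  compute its run-length BWT, the suffix array values at the run
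  boundaries, and the permuted longest-common-prefix (PLCP) array in
  $\bigO(n/\log_\sigma n+r)$ time. This is linear in the size of the
  input and the run-length output, and it removes the polylogarithmic
  factor from the bounds of Kempa (SODA 2019). We compute the LZ77
  parsing in $\bigO(n/\log_\sigma n+r(\log\log n)^2)$ time. With no
  assumption on repetitiveness, we compute the BWT and the LZ77
  parsing in $\bigO(n\log\sigma/(\sqrt{\log n}\,(\log\log
  n)^\epsilon))$ time for every constant $\epsilon<1/4$, using the
  recent algorithms for integer multiplication. This improves the
  $\bigO(n\log\sigma/\sqrt{\log n})$ bounds of Kempa and Kociumaka
  (STOC 2019, FOCS 2024), which were known to be optimal unless
  counting inversions, respectively dictionary matching, can be sped
  up. Indeed, we also count inversions in $\bigO(n\sqrt{\log
  n}/(\log\log n)^\epsilon)$ time, improving on Chan and
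  P\u{a}tra\c{s}cu (SODA 2010). All algorithms are deterministic.
\end{abstract}

\section{Introduction}

A text of length $n$ over an alphabet of size $\sigma$ fits in
$\bigO(n/\log_\sigma n)$ machine words. The FM-index~\cite{FM} and the
compressed suffix array~\cite{GV} support pattern matching within this
space, and on repetitive texts the $r$-index~\cite{rindex} needs only
$\bigO(r)$ words, where $r$ is the number of runs in the
Burrows--Wheeler transform (BWT)~\cite{BW}. To build these and related
indexes one computes the BWT, the permuted longest-common-prefix
(PLCP) array, or the LZ77 parsing~\cite{LZ77}. Each of them can be
obtained in $\bigO(n)$ time, but this can exceed the time needed to
read the text by a factor of $\log n$.

Kempa~\cite{Kempa} closed this gap for highly repetitive texts. His
algorithms take $\bigO(n/\log_\sigma n)$ time plus $\bigO(r\log^7n)$
for the BWT, $\bigO(r\log^{11}n)$ for the PLCP array, and
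$\bigO((r+z)\log^9n)$ for the LZ77 parsing with $z$ phrases.
Ellert~\cite{Ellert} reduced the last term to $\bigO(z\log^{3+\eta}z)$
for any constant $\eta>0$, in optimal space. Conversions between the
run-length BWT and LZ77 were studied in~\cite{PP,KK20}.

For arbitrary texts, Kempa and Kociumaka achieved
$\bigO(n\log\sigma/\sqrt{\log n})$ time for the BWT~\cite{KK19},
compressed suffix arrays~\cite{KK23,KK26}, and LZ77~\cite{KK24}. With
these tools, the suffix array and LCP values at the run boundaries
cost an additional $\bigO(r\log^\eta n)$ time; see~\cite{Fujimaru}.
They also showed that a faster BWT algorithm would improve the
$\bigO(n\sqrt{\log n})$ bound of Chan and P\u{a}tra\c{s}cu~\cite{CP}
for counting inversions, and that progress on BWT, LZ77, or inversions
would speed up dictionary matching~\cite{KK19,KK25}.

\paragraph*{Our Contribution}

We improve the bounds in both settings.

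First, we compute the run-length BWT, the suffix array values at the
run boundaries, and the PLCP array in $\bigO(n/\log_\sigma n+r)$ time
(Theorems~\ref{thm:bwt} and~\ref{thm:plcp}). For output listed run by
run, this is optimal for every value of $r$. The time is proportional
to the size of the packed text as soon as $n/r=\Omega(\log_\sigma n)$.
We start from the reduction of the BWT to a wavelet tree given
in~\cite{KK19}. The new ingredient is a wavelet tree construction that
spends constant time per input word and per output run.

Second, we compute the LZ77 parsing in $\bigO(n/\log_\sigma
n+r\log^2(2n/r))$ time (Theorem~\ref{thm:lz}). The second term can be
replaced by $r(\log\log n)^2$, or by $z\log n(\log\log n)^3$, so the
time is also below that of~\cite{Ellert}. The algorithm runs Rauzy
induction~\cite{Rauzy}, a tool from the theory of interval exchanges,
on the function $\Phi$ of the text.

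Third, for every constant $\epsilon<1/4$, we compute the BWT and the
LZ77 parsing of an arbitrary text in
\[
  \bigO\left(\frac{n\log\sigma}{\sqrt{\log n}\,(\log\log n)^\epsilon}\right)
\]
time, and we count the inversions among $n$ integers in
$\bigO(n\sqrt{\log n}/(\log\log n)^\epsilon)$ time
(Theorems~\ref{thm:bwt-all}, \ref{thm:lz-all}, and~\ref{thm:inv}).
Dictionary matching inherits the speedup through the reduction
in~\cite{KK25}. Hence the $\sqrt{\log n}$ factor shared by these
problems is not optimal. This part uses, as a black box, OpenAI's
recent algorithms for integer multiplication~\cite{OAI1,OAI2}. The
closest related work is that of Li, Li, and Liu~\cite{LLL}, who used
the data movement underlying those algorithms to speed up sorting in
external memory. We obtain an analogous gain in the word RAM, with a
machine word playing the role of a disk block.

\section{Preliminaries}

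We work in the word RAM with words of $\Theta(\log n)$ bits and measure
space in words. Logarithms are binary, and $n$ is assumed to be large.
The text $T[1..n]$ is over $[0..\sigma)$, where $2\le\sigma\le n$, and
is \emph{packed} into $\bigO(n/\log_\sigma n)$ words. Its last symbol
$\$=0$ occurs nowhere else. We set $T[0]=T[n]$. The shortest period of
a string $X$ is $\per(X)$, and $\lcp(i,j)$ is the length of the longest
common prefix of $T[i..n]$ and $T[j..n]$.

The suffix array $\SA[1..n]$ lists the starting positions of the
suffixes in lexicographic order, and $\BWT[i]=T[\SA[i]-1]$. A
\emph{run} is a maximal block of equal symbols, and $r$ is the number
of runs in $\BWT$. The \emph{sampled RLBWT} lists, for each run
$\BWT[i..i']$ in order, its symbol, its length, $\SA[i]$, and
$\SA[i']$.

Let $\Phi[\SA[i]]=\SA[i-1]$ for $i>1$ and $\Phi[\SA[1]]=\SA[n]$, and let
$\PLCP[j]=\lcp(j,\Phi[j])$. The bitvector $\SPLCP[1..2n]$ has ones
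exactly at the positions $2j+\PLCP[j]$~\cite{Sada}. A position $\SA[i]$
is \emph{irreducible} if a run starts at $i$. In particular, position
$1$ is irreducible.

\begin{lemma}[\cite{KMP}]\label{lm:reducible}
  If $j$ is not irreducible, then $\Phi[j]=\Phi[j-1]+1$ and
  $\PLCP[j]=\PLCP[j-1]-1$.
\end{lemma}

We use two standard devices throughout. Radix sort stably sorts $N$
keys of $\bigO(\log n)$ bits in $\bigO(N+n^{1/10})$ time. A function of
at most $\frac13\log n$ bits that is computable in polylogarithmic time
can be tabulated in $o(\sqrt n)$ time and then evaluated by one
\emph{lookup}. In particular, lookups let us scan and recode packed
arrays in constant time per word.

Let $b$ be the least power of two with $2^b>\sigma$. Then
$b=\Theta(\log\sigma)$ bits hold a text symbol or a padding symbol
$\#$. We fix $\tau=\lfloor\log n/(30b)\rfloor$, so that $2^{3\tau b}\le
n^{1/10}$. If $\tau<3$, then $\log_\sigma n=\bigO(1)$ and all our
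bounds for texts follow from linear-time algorithms~\cite{KS,KMP,CI}.
We thus assume $\tau\ge3$, which gives $\tau=\Theta(\log_\sigma n)$.

\begin{theorem}[\cite{KK19}]\label{thm:sss}
  In $\bigO(n/\log_\sigma n)$ time and space one can build a structure
  that returns $\lcp(i,j)$ in constant time, and a set
  $S\subseteq[1..n-2\tau+1]$ of size $m=\bigO(n/\tau)$, listed both in
  text order and in the order of the suffixes $T[s..n]$, such that:
  \begin{enumerate}
  \item (Consistency) For $i,j\le n-2\tau+1$, if
    $T[i..i+2\tau)=T[j..j+2\tau)$, then $i\in S$ iff $j\in S$.
  \item (Density) For $i\le n-3\tau+2$, we have
    $S\cap[i..i+\tau)=\emptyset$ iff $p:=\per(T[i..i+3\tau-1))\le\tau/3$.
  \item If the conditions in 2 hold and $s$ is the first element of $S$
    after $i$, then $T[i..s+2\tau-1)$ is the longest prefix of
    $T[i..n]$ with period $p$.
  \end{enumerate}
\end{theorem}

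We call the elements of $S$ \emph{samples}. Since $\$$ is unique,
density gives $\max S\ge n-3\tau+2$. For a sample $s$, we write $s^-$
for the preceding sample in text order, or $0$ if there is none.

\section{Run-Length Wavelet Trees}
\label{sec:wavelet}

Let $W_1,\dots,W_m$, $m\le n$, be strings of length $\ell$ over an
alphabet $\Gamma=[0..2^\beta)$, $\beta\ge1$, each stored in one word.
For $Y\in\Gamma^{<\ell}$, let $I_Y$ be the increasing list of indices
$i$ such that $Y$ is a prefix of $W_i$. Let $B_Y$ be the string of
symbols $W_i[|Y|+1]$ for $i\in I_Y$. The strings $Y$ with nonempty
$I_Y$ are the \emph{nodes} of the \emph{wavelet tree}~\cite{GGV}; there
are fewer than $|\Gamma|^\ell$ of them. Let $R$ be the total number of
runs in all $B_Y$. To \emph{describe} a run is to give its symbol, its
length, and its first and last index. In this section we describe all
runs, in order for each node, in time essentially $\bigO(m+R)$.

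\subsection{Weighted Sequences}

We store the lcp values of adjacent strings, as in the positional
BWT~\cite{Durbin}. These values are short, so we can move many of them
at once. The indices are long, and we touch them only at run
boundaries. For later use we allow weights; the length of a run then
means its total weight.

\begin{lemma}\label{lm:weighted}
  Suppose that $|\Gamma|^\ell\le n^{1/5}$ and that each $W_i$ has a
  weight in $[1..\lceil\log n\rceil]$. Given lookup tables depending
  only on $n$, all runs can be described in
  $\bigO(m+R+m\ell\log\log n/\log n+n^{3/10})$ time.
\end{lemma}

\begin{proof}
  A \emph{link} is a pair $(i,j)$ of indices that are adjacent in some
  list $I_Y$. Suppose $W_i\ne W_j$, and let $Z$ be their longest common
  prefix, which is computable in constant time. The pair is adjacent in
  every node on the path from $Y$ to $Z$, and it is a run boundary in
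  $B_Z$ and nowhere else. When a link first appears, we put it in a
  bucket owned by $Z$. We process the nodes top-down, so when we reach a
  node, its bucket holds exactly its run boundaries.

  For a node $Y$ we also keep the first and last element of $I_Y$ and a
  packed array $A_Y$ with one cell of $\bigO(\log\log n)$ bits for each
  $j\in I_Y$. The cell holds the weight of $j$ and the lcp of $W_j$ with
  the preceding string in $I_Y$ (or $\ell$ if there is none). The array
  of the root and the links $(i,i+1)$ are created in $\bigO(m)$ time.

  To process $Y$, we radix sort its bucket. This gives the first and
  last index, and hence the symbol, of every run in order. The runs
  other than the first start at the cells with lcp value $|Y|$. We
  locate these cells and sum the weights between them by lookups. This
  describes the runs of $B_Y$.

  If $|Y|<\ell-1$, we allocate the arrays of the children, whose sizes
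  are now known, and go through the runs in order. A run of symbol $c$
  is appended to $A_{Yc}$ by copying its cells word by word. Only its
  first cell needs correcting. If the run is not the first run of $c$,
  its first index forms a new link with the last index of the previous
  run of $c$. We compute their lcp, write it to the cell, and put the
  link in its bucket. Otherwise we write $\ell$. No other links first
  appear in $Yc$.

  A node with $R_Y$ runs takes $\bigO(R_Y+|I_Y|\log\log n/\log
  n+n^{1/10})$ time. There are at most $n^{1/5}$ nodes, and
  $\sum_Y|I_Y|=m\ell$.
\end{proof}

\subsection{Grouping the Levels}

For $\ell=\Theta(\log n)$, Lemma~\ref{lm:weighted} loses a factor of
$\log\log n$. We remove it by applying the lemma twice.

\begin{theorem}\label{thm:wavelet}
  If $|\Gamma|^\ell\le n^{1/10}$, then all runs of the wavelet tree can
  be described in $\bigO(m+R+\sqrt n)$ time and space.
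\end{theorem}

\begin{proof}
  Let $k=\min(\ell,\lceil\log\log n\rceil)$. Pad the strings with zeros
  so that $k$ divides $\ell$. Now $|\Gamma|^\ell\le n^{1/5}$, and $R$
  has grown by at most $n^{1/5}$. Read each string as $\ell/k$ symbols
  over $\Gamma^k$, and call the resulting wavelet tree \emph{coarse}.

  A run boundary in a coarse node $Y$ is a pair adjacent in $I_Y$ whose
  longest common prefix $Z$ satisfies $|Y|\le|Z|<|Y|+k$. This pair is
  also a run boundary of $B_Z$, and $Z$ determines $Y$. Hence the coarse
  tree has $R^*\le R+n^{1/5}$ runs. Since $\ell=\bigO(\log n)$,
  Lemma~\ref{lm:weighted} with unit weights describes them in
  $\bigO(m+R+n^{3/10})$ time.

  Cut every coarse run into the fewest possible parts of length at most
  $\lceil\log n\rceil$. There are at most $R^*+m\ell/\log n=\bigO(R^*+m)$
  parts in total. Regard a part as a string in $\Gamma^k$, weighted by
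  its length, and apply Lemma~\ref{lm:weighted} to the parts of each
  coarse node $Y$. A node $Y'$ of the resulting tree has the same runs,
  with the same lengths, as the node $YY'$ of the original tree. The
  parts of one coarse run are equal and adjacent, so they are never
  separated. Thus every reported run starts and ends at an end of a
  coarse run, where we know the original index. As $k\log\log
  n=\bigO(\log n)$, these calls take $\bigO(m+R+n^{1/5}\cdot n^{3/10})$
  time in total.
\end{proof}

\section{Construction of BWT}
\label{sec:bwt}

In this section we compute the sampled RLBWT in $\bigO(n/\log_\sigma
n+r)$ time. The division into regular and periodic positions, and the
order of the periodic suffixes, follow~\cite{KK19}. We include the
proofs because we also need the suffix array values and a bound on the
number of runs.

\subsection{Algorithm Overview}

For $i\le\max S$, let $s(i)$ be the least sample that is at least $i$.
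Every position gets a \emph{label}:
\begin{itemize}
\item $i$ is \emph{regular} if $s(i)-i<\tau$, and its label is
  $T[i..s(i)+2\tau)$;
\item $i$ is \emph{periodic} if $s(i)-i\ge\tau$, and its label is
  $T[i..i+3\tau-1)$;
\item $i$ is \emph{final} if $i>\max S$, and its label is $T[i..n]$.
\end{itemize}
If the label of $i$ occurs at $i'$, then $i'$ has the same kind and the
same label. This follows from consistency, density, and the uniqueness
of $\$$, respectively. Therefore the positions with label $X$ form a
range of $\SA$, which we call the \emph{block} of $X$. No label is a
proper prefix of another, so the blocks are ordered as their labels.
Labels are shorter than $3\tau$, so there are at most $n^{1/10}$ blocks.

A \emph{fragment} is a range of $\SA$ on which $\BWT$ is constant,
given by its symbol, its length, and its first and last $\SA$ value. We
partition each block into fragments and then concatenate the blocks.
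Each of the fewer than $3\tau$ final positions is a block by itself.

\subsection{Regular Blocks}
\label{sec:regular}

For a sample $s$, let $g_s=\min(\tau,s-s^-)$ and
\[
  W_s=T[s+2\tau-1]\,T[s+2\tau-2]\cdots T[s-g_s]\,\#^{\tau-g_s}.
\]
We order these strings of length $3\tau$ by the suffixes $T[s..n]$ and
consider their wavelet tree, identifying each index with its sample.
Call a node $Y$ \emph{live} if $|Y|\ge2\tau$ and $B_Y$ contains a
symbol other than $\#$.

\begin{lemma}\label{lm:regular}
  The reverses of the live nodes are exactly the regular labels. If $Y$
  is live, $|Y|=2\tau+d$, and $X$ is the reverse of $Y$, then the block
  of $X$ consists of the positions $s-d$ for $s\in I_Y$, in this order,
  and $B_Y$ is the corresponding part of $\BWT$. Moreover, $R\le
  r+\bigO(n^{1/5})$.
\end{lemma}

\begin{proof}
  Let $i$ be regular with label $X$, and put $s=s(i)$ and $d=s-i$. Then
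  $g_s>d$, so $W_s$ begins with the reverse $Y$ of $X$, followed by
  $T[i-1]$. In particular, $Y$ is live and $s\in I_Y$.

  Conversely, let $Y$ be live. Some $s\in I_Y$ has $g_s>d$, so $s-d$ is
  regular with label $X$. For any $s'\in I_Y$ we have
  $T[s'-d..s'+2\tau)=X$. Here $s'-d\ne0$, because $X$ does not start
  with $\$$. Thus $s'-d$ has label $X$ too. All suffixes in the block
  share their first $d$ symbols, so they are ordered as the suffixes
  $T[s'..n]$.

  The live nodes correspond to disjoint parts of $\BWT$, so they have
  at most $r+n^{1/10}$ runs together. Any other node with $|Y|\ge2\tau$
  has one run. If $|Y|<2\tau$, then the symbol contributed by $s$
  depends only on $T[s..s+2\tau)$. Samples that agree on this substring
  are consecutive, so $B_Y$ has at most $n^{1/10}$ runs.
\end{proof}

The padding is what bounds $R$. Without it, one run of $\BWT$ could
appear in the tree once for each nearby sample.

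\subsection{Periodic Blocks}
\label{sec:periodic}

A sample $s$ with $s-s^->\tau$ has a \emph{stretch} $(s^-..s-\tau]$ of
length $\lambda_s=s-\tau-s^-$. The stretches partition the periodic
positions. We say that $s-\tau-j$ has \emph{offset}
$j\in[0..\lambda_s)$, and that the position with offset $\lambda_s-1$
is the \emph{head}.

Let $e=s+2\tau-1$. By Theorem~\ref{thm:sss} and the periodicity
lemma~\cite{FW}, all labels in the stretch have the same shortest
period $p\le\tau/3$, the string $T(s^-..e)$ has period $p$, and
$T[e]\ne T[e-p]$. The \emph{sign} of the stretch is $-$ if
$T[e]<T[e-p]$, and $+$ otherwise. Its \emph{class} is the pair formed
by $T[s-\tau..e)$ and the sign. There are $\bigO(n^{1/10})$ classes,
and the class of a stretch is found in constant time.

Let $X$ be a string of length $3\tau-1$ with $p=\per(X)\le\tau/3$, and
let $X^\infty$ be its infinite extension with period $p$. Put
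$V(X,j)=X^\infty[j+1..j+3\tau)$. This string depends only on $X$ and
$j\bmod p$. It has shortest period $p$, so together with $j$ it
determines $X$. The \emph{slice} $(X,\pm,j)$ is the list of positions
$s-\tau-j$ over the stretches of class $(V(X,j),\pm)$ with
$\lambda_s>j$, ordered by $T[s..n]$.

\begin{lemma}\label{lm:slices}
  The block of a periodic label $X$ is the concatenation of the slices
  \[
    (X,-,0),\ (X,-,1),\ (X,-,2),\ \dots,\ (X,+,2),\ (X,+,1),\ (X,+,0).
  \]
  Every position in the block that is not a head has BWT symbol $X[p]$.
\end{lemma}

\begin{proof}
  The position with offset $j$ has label $X$ exactly when
  $T[s-\tau..e)=V(X,j)$. Its suffix then agrees with $X^\infty$ on
  exactly $3\tau-1+j$ symbols, and the sign tells whether it is smaller
  or larger than $X^\infty$. This orders the slices. Suffixes in one
  slice share their first $\tau+j$ symbols, so they are ordered by
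  $T[s..n]$. If $i$ is not a head, then $T[i-1]=T[i-1+p]=X[p]$.
\end{proof}

There can be too many slices to enumerate, but there are few distinct
stretch lengths.

\begin{lemma}\label{lm:periodic}
  All periodic blocks can be partitioned into $\bigO(n/\tau)$ fragments
  in $\bigO(n/\tau)$ time and space.
\end{lemma}

\begin{proof}
  Let $\mu_1<\dots<\mu_h$ be the distinct stretch lengths, and let
  $\mu_0=0$. Since $\sum_s\lambda_s\le n$, we have $h\le\sqrt{2n}$. We
  run $h$ rounds. In round $t$, each class has a doubly linked list of
  its stretches of length at least $\mu_t$, ordered by $T[s..n]$, and
  we know the size of the list. These lists give all slices with
  offsets in $[\mu_{t-1}..\mu_t)$. For every string $X$ as above and
  each sign, we do two things.

  First, the slices with offsets in $[\mu_{t-1}..\mu_t-1)$ contain no
  heads, so together they form one fragment, unless they are all empty.
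  They use $p$ lists cyclically. We get the length of the fragment from
  the $p$ list sizes, and its ends by inspecting the first $p$ and the
  last $p$ offsets. This takes $\bigO(\tau)$ time.

  Second, the slice with offset $\mu_t-1$ is given by a single list,
  which no other $X$ uses for this offset. Its heads belong to the
  stretches of length exactly $\mu_t$. Each head becomes a fragment, and
  so does each nonempty gap around the heads. For this we need the heads
  in list order, their neighbours, and their ranks in the list. One
  initial radix sort of all stretches by length, class, and suffix rank
  gives the order. The links give the neighbours. At the end of the
  round we delete the stretches of length $\mu_t$.

  For the ranks, we also keep each list in an array, with a packed
  bitvector marking the entries not yet deleted. We rebuild the array
  when half of its entries are deleted, at constant amortized cost per
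  deletion. One scan of the bitvector gives the ranks of all heads in a
  list of size $x$, in $\bigO(1+x/\log n)$ time plus constant time per
  head. A stretch survives at most $\lambda_s$ rounds, so the sizes $x$
  sum to at most $n$ over all lists and rounds.

  The total time is $\bigO(h\,n^{1/10}\tau+n/\log n+m)=\bigO(n/\tau)$.
  Lemma~\ref{lm:slices} tells how to arrange the fragments within each
  block.
\end{proof}

\subsection{Putting Things Together}

\begin{theorem}\label{thm:bwt}
  Given the packed text $T$, its sampled RLBWT and its packed BWT can
  be computed in $\bigO(n/\log_\sigma n+r)$ time and space.
\end{theorem}

\begin{proof}
  We apply Theorem~\ref{thm:sss} and form each $W_s$ in constant time.
  By Theorem~\ref{thm:wavelet} and Lemma~\ref{lm:regular}, we obtain
  the fragments of all regular blocks in $\bigO(m+r+\sqrt n)$ time.
  Lemma~\ref{lm:periodic} handles the periodic blocks. We sort the
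  labels, concatenate the blocks, and merge adjacent fragments with
  equal symbols. In the packed BWT, a run of length $x$ is written in
  $\bigO(1+x/\tau)$ time.
\end{proof}

\section{Construction of PLCP}

The suffix array values in the sampled RLBWT leave only one lcp query
to be made per run.

\begin{theorem}\label{thm:plcp}
  Given the packed text $T$, the bitvector $\SPLCP$ and the values
  $\Phi[j]$ and $\PLCP[j]$ for all irreducible $j$, in text order, can
  be computed in $\bigO(n/\log_\sigma n+r)$ time and space.
\end{theorem}

\begin{proof}
  An irreducible $j$ is the first $\SA$ value of a run, and $\Phi[j]$ is
  the last $\SA$ value of the cyclically preceding run. We get both from
  Theorem~\ref{thm:bwt}, compute $\lcp(j,\Phi[j])$ by
  Theorem~\ref{thm:sss}, and radix sort by $j$. By
  Lemma~\ref{lm:reducible}, the values $2j+\PLCP[j]$ from one
  irreducible position up to, but excluding, the next are consecutive
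  integers. So $\SPLCP$ is a union of $r$ known intervals of ones, which
  we write in $\bigO(n/\log n+r)$ time.
\end{proof}

\section{Construction of LZ77 Parsing}
\label{sec:lz}

\subsection{Definitions}

The LZ77 parsing splits $T$ into phrases from left to right. The phrase
at position $j$ is the longest prefix of $T[j..n]$ that also starts at
some $i<j$, or a single symbol if that prefix is empty. We report its
length and such an $i$, if any. The number $z$ of phrases satisfies
$z=\bigO(n/\log_\sigma n)$~\cite{LZ76} and
$z=\bigO(r\log(2n/r))$~\cite{GNP}.

For $k\in[1..n]$, let $\Phi_k$ be the permutation of $[1..k]$ that maps
$j$ to the first element of $\Phi[j],\Phi[\Phi[j]],\dots$ that is at
most $k$. It is a single cycle, which visits the suffixes starting in
$[1..k]$ in decreasing lexicographic order. Among the suffixes starting
before $j>1$, the longest match with $T[j..n]$ is attained by one of
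its two lexicographic neighbours~\cite{CI}. Hence the phrase at $j$ is
found from $\Phi_j[j]$ and $\Phi_j^{-1}[j]$ with two lcp queries.

\subsection{Algorithm Overview}

We represent $\Phi_k$ by \emph{pieces}. A piece $u$ has an \emph{upper}
and a \emph{lower} interval, both of length $|u|$, and $\Phi_k$
translates the former onto the latter. The upper intervals partition
$[1..k]$, and so do the lower ones. Exchanging the two rows gives a
representation of $\Phi_k^{-1}$.

By Lemma~\ref{lm:reducible} and Theorem~\ref{thm:plcp}, we know a
representation of $\Phi_n$ with $r$ pieces. We cut them into at most
$2r$ pieces of length at most $\Delta=\lceil n/r\rceil$. We then
decrease $k$ from $n$ to $1$ in \emph{phases}, never creating or
lengthening a piece. Finally, we undo the phases, so that $k$ grows,
and parse the text along the way.

\subsection{Phases}

The phases are those of Rauzy induction~\cite{Rauzy}, accelerated as by
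Zorich~\cite{Zorich}. We count them with a logarithmic potential, as is
done for tracing curves on surfaces~\cite{AHT,EN}.

Let $k>1$, and let $u$ and $v$ be the pieces whose upper and lower
intervals, respectively, contain $k$. They differ, since $k$ is not a
fixed point. The longer one is the \emph{winner}, with ties broken
arbitrarily. By symmetry, assume that $u$ wins. Its lower interval lies
$\delta>0$ positions to the left of its upper interval. Let $U$ be the
sequence of pieces whose lower intervals tile $(k-\delta..k]$. It ends
with $v$.

\begin{lemma}\label{lm:step}
  Let $U'$ be a suffix of $U$ of total length $\gamma\le|u|$. Remove the
  last $\gamma$ positions from both intervals of $u$, and shift the
  lower intervals of $U'$ to the left by $\delta$. The result represents
  $\Phi_{k-\gamma}$.
\end{lemma}

\begin{proof}
  The positions $(k-\gamma..k]$ lie in the upper interval of $u$. So
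  $\Phi_k$ maps them to $(k-\delta-\gamma..k-\delta]$, which lies within
  $[1..k-\gamma]$ because $\gamma\le\delta$. Their preimages form the
  upper intervals of $U'$. These are exactly the positions whose image
  changes, and it decreases by $\delta$.
\end{proof}

A phase consists of two steps.
\begin{enumerate}
\item Let $t=\lfloor(|u|-1)/\delta\rfloor$, and apply
  Lemma~\ref{lm:step} $t$ times with $U'=U$. We do this at once, by
  shortening $u$ by $t\delta$ and shifting the lower intervals of $U$ by
  $t\delta$. Now $1\le|u|\le\delta$.
\item Apply Lemma~\ref{lm:step} with the longest suffix $U'$ of $U$
  whose total length is at most $|u|$. Delete $u$ if it becomes empty.
\end{enumerate}
In a phase, the winner loses at least $|v|$ positions. If it survives,
then $U'\ne U$. The lower row then ends with the piece that preceded
$U'$, and by the choice of $U'$ this piece is longer than what remains
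of $u$. So it wins the next phase, against $u$.

\begin{lemma}\label{lm:phases}
  There are at most $2r(\log\Delta+2)$ phases.
\end{lemma}

\begin{proof}
  The potential $\sum_u\log|u|$ is initially at most $2r\log\Delta$. It
  never increases and is never negative. Split the phases into at most
  $2r$ series by cutting after every deletion. The very last phase
  deletes a piece, since it leaves only one. It suffices to show that a
  series of $h\ge2$ phases decreases the potential by at least $h-2$.

  Let $w_i$ and $w_i'$ be the lengths of the winner before and after
  phase $i$ of the series. For $i\ge2$, the remarks above give $w_i\ge
  w_i'+w_{i-1}'\ge2\sqrt{w_i'w_{i-1}'}$. Thus, for $2\le i<h$, phase $i$
  decreases the potential by
  \[
    \log(w_i/w_i')\ge1+\tfrac12(\log w_{i-1}'-\log w_i').
  \]
  These decreases sum to at least $h-2-\frac12\log w_{h-1}'$. Phase $h$
  deletes its winner and decreases the potential by $\log w_h\ge\log
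  w_{h-1}'$.
\end{proof}

\begin{lemma}\label{lm:query}
  Suppose that the phase above turns $\Phi_k$ into $\Phi_{k'}$. For
  $j\in(k'..k]$ we have $\Phi_j[j]=j-\delta$ and
  $\Phi_j^{-1}[j]=\Phi_k^{-1}[j^*]$, where
  $j^*=j+\delta\lfloor(k-j)/\delta\rfloor$.
\end{lemma}

\begin{proof}
  Before the phase, $(k'..k]$ lies in the upper interval of $u$. So
  $\Phi_k[j]=j-\delta<j$, and iterating $\Phi_k^{-1}$ from $j$ visits
  $j+\delta,j+2\delta,\dots,j^*$. The position $j^*$ lies in the lower
  interval of a piece of $U$. Its preimage therefore precedes the upper
  interval of $u$, and is at most $k'<j$.
\end{proof}

\subsection{Algorithm Summary}

We divide $[1..n]$ into at most $r$ \emph{cells} of width $\Delta$. For
each row and each cell, an AVL tree holds the left endpoints of the
intervals that start in the cell. A node has a parent pointer and
stores its key relative to the key of its parent. A piece points to its
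two nodes and back. Searching, splitting, joining, shifting all keys of
a tree, and finding the key of a given node each take
$\bigO(\log(2\Delta))$ time.

Since pieces have length at most $\Delta$, the interval containing a
given position is found by searching two cells. This lets us find $u$,
$v$, $\delta$, and $U'$, and evaluate $\Phi_k$ and $\Phi_k^{-1}$. Each
step of a phase shifts all endpoints in a range of width at most
$|u|\le\Delta$ into a disjoint range vacated by $u$. (If $u$ becomes
empty, we remove its endpoints first.) Both ranges meet at most two
cells, so the step takes $\bigO(1)$ tree operations. A record of
$\bigO(1)$ words suffices to undo the phase in the same way.

\begin{theorem}\label{thm:lz}
  Given the packed text $T$, its LZ77 parsing can be computed in
  $\bigO(n/\log_\sigma n+r\log^2(2n/r))$ time and $\bigO(n/\log_\sigma
  n+r\log(2n/r))$ space.
\end{theorem}

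\begin{proof}
  We build the trees and run all phases, keeping their records. By
  Lemma~\ref{lm:phases}, this takes $\bigO(r\log^2(2\Delta))$ time. The
  first phrase is $T[1]$. For each later phrase, starting at $j$, we
  undo phases until $k\ge j$. Lemma~\ref{lm:query} applies to the last
  phase undone and gives $\Phi_j[j]$ and $\Phi_j^{-1}[j]$ in
  $\bigO(\log(2\Delta))$ time. Two lcp queries then give the phrase.
  There are $z=\bigO(r\log(2\Delta))$ phrases.
\end{proof}

Distinguishing whether $n/r\le\log^2n$ shows that the time is
$\bigO(n/\log_\sigma n+r(\log\log n)^2)$. It is also known that
$r=\bigO(z\log z\max(1,\log\frac{n}{z\log z}))$~\cite{KK20}. If $z\le
n/\log^6n$, the term depending on $r$ is thus negligible, and otherwise
$r=\bigO(z\log n\log\log n)$. Hence the time is also
$\bigO(n/\log_\sigma n+z\log n(\log\log n)^3)$.

\section{Construction for Arbitrary Texts}
\label{sec:all}

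The known algorithms for inversions and packed wavelet
trees~\cite{CP,BGKS,MNV} cut the keys into digits of about $\sqrt{\log
n}$ bits, pack the digits into words, and process one bit of every
digit per pass. We keep this scheme, but process $\Theta(\log\log n)$
bits at the cost of $o(\log\log n)$ passes. We rely on the following
result.

\begin{theorem}[\cite{OAI1,OAI2}]\label{thm:mult}
  For every constant $\alpha>1/2$, a deterministic multitape Turing
  machine multiplies two $N$-bit integers in $\bigO(N\log^\alpha N)$
  steps.
\end{theorem}

The first such bound with $\alpha<1$ is in~\cite{OAI1}. We quote the
exponent $1/2+o(1)$ of~\cite{OAI2} from~\cite[Section~2]{LLL}. The
proofs below work for any $\alpha<1$ for which such a machine exists,
and give $\epsilon=(1-\alpha)/2$. So~\cite{OAI1} alone yields the
results of this section for some $\epsilon>0$.

Fix $\alpha$ and $\epsilon$ accordingly. Let $\kappa$ be the largest
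power of two with $2^\kappa\le\log^{1/20}n$, so
$\kappa=\Theta(\log\log n)$. Let $q$ be a prime with $2^\kappa<q\le
2^{\kappa+1}$, and put $K=q-1$. Let $L=\Theta(\sqrt{\log n}\,(\log\log
n)^\epsilon)$ be a power of two; it is divisible by $\kappa$. A
\emph{record} has $5L$ bits. A \emph{row} consists of $C$ records packed
in one word, where $C=\Theta(\log n/L)$ is the largest multiple of $K$
with $5LC\le\frac1{30}\log n$. All lookup tables in this section are
built once, in $\bigO(\sqrt n)$ time.

\subsection{Transposing Packed Matrices}

Harvey and van der Hoeven~\cite{HH} reduced transposition to
multiplication on Turing machines. We give an exact version of their
idea for rows stored in words.

\begin{lemma}\label{lm:transpose}
  Regard $K$ rows as a $K\times K$ matrix whose entries are groups of
  $C/K$ consecutive records. The matrix can be transposed in
  $\bigO(K(\log\log n)^\alpha)$ time.
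\end{lemma}

\begin{proof}
  We first note that two integers of $\bigO(K\log n)$ bits can be
  multiplied within this time. Following~\cite{HPV}, keep the tapes of
  the machine of Theorem~\ref{thm:mult} packed. For a small constant
  $c>0$, tabulate the effect of $c\log n$ steps as a function of the
  state and the cells within distance $c\log n$ of the heads. The
  machine makes $\bigO(K\log n(\log\log n)^\alpha)$ steps, and each
  lookup performs $c\log n$ of them.

  Index rows by $x\in\mathbb{Z}_K$ and columns by $y\in\mathbb{Z}_K$.
  Transposition is the result of applying, in this order,
  \[
    (x,y)\mapsto(x,y-x),\qquad (x,y)\mapsto(x+y,y),\qquad
    (x,y)\mapsto(x,x-y).
  \]
  The first and the last map take one lookup per row. The middle one
  rotates column $y$ by $y$ places.

  Cut the rows into $\kappa$-bit digits. Regard each digit as an element
  of $\mathbb{F}_q$ and store it in a field of $3\kappa+3$ bits. A row
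  now has $\rho\le\frac15\log n$ bits. Each digit position gives a vector
  $(a_x)_{0\le x<K}$ that must be rotated by its column number $y$. Let
  $\omega$ generate $\mathbb{F}_q^*$, which has order $K$. The rotation
  multiplies the Fourier coefficient $\hat a_\xi=\sum_xa_x\omega^{x\xi}$
  by $\omega^{\xi y}$. Multiplying all fields of a row by such constants,
  or reducing them modulo $q$, takes one lookup. It remains to transform
  all the vectors at once; the inverse transform is the same with
  $\omega^{-1}$, up to the factor $K^{-1}$.

  As in Bluestein's method~\cite{Bluestein},
  \[
    \hat a_\xi=\omega^{-\binom\xi2}\sum_{x=0}^{K-1}
      \Bigl(a_x\omega^{-\binom x2}\Bigr)\,\omega^{\binom{x+\xi}2}.
  \]
  Multiply the fields of row $x$ by $\omega^{-\binom x2}$ in
  $\mathbb{F}_q$, and let $A_x$ be the resulting row read as an integer.
  Compute the integer product
  \[
    \Bigl(\sum_{x=0}^{K-1}A_x\,2^{\rho(K-1-x)}\Bigr)\cdot
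    \Bigl(\sum_{j=0}^{2K-2}\bigl(\omega^{\binom j2}\bmod q\bigr)\,2^{\rho j}\Bigr).
  \]
  Each field of the product is a sum of at most $K$ terms below $q^2$,
  so no carry crosses a field. The $\rho$ bits starting at position
  $\rho(K-1+\xi)$ hold, modulo $q$, the sums needed for $\hat a_\xi$ in
  all the vectors. In total we use two multiplications and $\bigO(K)$
  further operations.
\end{proof}

\subsection{Splitting Packed Records}

\begin{lemma}\label{lm:distribute}
  A packed sequence of $N$ records can be stably distributed into
  $2^\kappa$ packed sequences, according to a given $\kappa$-bit field,
  in $\bigO((N/C+K)(\log\log n)^\alpha)$ time.
\end{lemma}

\begin{proof}
  We process groups of $K$ rows, padding the last group with dummy
  records that are discarded afterwards. It suffices to sort each group
  stably in $\bigO(K(\log\log n)^\alpha)$ time and to know its bucket
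  sizes. The sorted group consists of $2^\kappa\le K$ segments, which are
  appended to their destinations in $\bigO(K)$ time.

  We use the classical three-stage routing of a permutation of a
  $K\times C$ array. Join the source row of every record to its
  destination row. This bipartite multigraph is $C$-regular, so by
  K\H{o}nig's theorem its edges can be properly coloured with $C$
  colours. First permute each row so that every record is in the column
  given by its colour. Then permute each column so that every record is
  in its destination row. Finally permute each row again. After the
  transposition of Lemma~\ref{lm:transpose}, each row holds $C/K$ whole
  columns, so the middle stage also acts within rows. The whole
  permutation thus takes two transpositions and $3K$ permutations of
  single rows.

  These $3K$ permutations and the bucket sizes depend only on the
  $\kappa$-bit fields of the group. The fields have $KC\kappa=o(\log n)$
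  bits in total and are gathered with $K$ lookups. They index a table of
  size $n^{o(1)}$ that stores the required information. A permutation of
  a row is encoded in $\bigO(C\log C)=o(\log n)$ bits, so it is applied
  with one lookup.
\end{proof}

The \emph{key} of a record is its first $L$ bits. For a bit string $Y$,
let $Q_Y$ be the subsequence of records whose keys begin with $Y$.

\begin{lemma}\label{lm:split}
  Given $N$ records, the following can be computed in $\bigO(N+2^L\log
  n)$ time and space:
  \begin{enumerate}
  \item the packed sequences $Q_Y$ for all $Y$ with $|Y|\le L$ and
    $\kappa\mid|Y|$;
  \item for a given power of two $\beta\le L$, the packed strings $B_Y$
    of the wavelet tree of the keys, read as strings of $\beta$-bit
    symbols.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For the first part, apply Lemma~\ref{lm:distribute} top-down. There are
  $L/\kappa$ levels with $N$ records each, and at most $2^L$ calls. Since
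  $2\epsilon+\alpha=1$, the time is
  \[
    \bigO\Bigl(\frac L\kappa\cdot\frac{NL}{\log n}(\log\log n)^\alpha
      +2^L\log n\Bigr)=\bigO(N+2^L\log n).
  \]

  For the second part, if $\beta\ge\kappa$, then each $B_Y$ is extracted
  from one of these sequences by lookups. Otherwise, extract from each
  $Q_Y$ with $|Y|<L$ the $\kappa$ bits of every key that follow $Y$.
  Split these short fields one bit at a time, with one lookup per
  $\Theta(\log n)$ bits, and extract the next symbols at every depth
  divisible by $\beta$. Over all $L$ depths, this takes
  $\bigO(L\cdot N\kappa/\log n+2^L)=\bigO(N+2^L)$ time.
\end{proof}

\subsection{Computing the BWT}

\begin{theorem}\label{thm:bwt-all}
  For every constant $\epsilon<1/4$, the BWT of a packed text $T$ can be
  computed in $\bigO(n\log\sigma/(\sqrt{\log n}\,(\log\log n)^\epsilon))$
  time and $\bigO(n/\log_\sigma n)$ space.
\end{theorem}

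\begin{proof}
  The time bound equals $\bigO(nb/L)$. If $b>L$, we use the
  $\bigO(n)$-time algorithm of~\cite{MNN}. Otherwise $b$ divides $L$.
  The periodic and final blocks take $\bigO(n/\tau)$ time by
  Lemma~\ref{lm:periodic}. By Lemma~\ref{lm:regular}, it remains to
  compute the packed strings $B_Y$ for the strings $W_s$ of
  Section~\ref{sec:regular}.

  Read the $W_s$ as strings of at most $\frac1{10}\log n$ bits, followed
  by zeros. For each multiple $d$ of $L$ below $3\tau b$, stably sort
  them by their first $d$ bits. For each of the at most $n^{1/10}$ groups
  with a common prefix, apply Lemma~\ref{lm:split} with $\beta=b$ and
  with the next $L$ bits as keys. This gives all $B_Y$ with $d\le
  b|Y|<d+L$ in $\bigO(m+\sqrt n)$ time and space. There are $\bigO(\log
  n/L)$ values of $d$, so the total time is $\bigO((n/\tau)\log
  n/L)=\bigO(nb/L)$. The space is reused, and the strings $B_Y$ occupy
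  $\bigO(n/\tau)$ words in total.
\end{proof}

\subsection{Computing the LZ77 Parsing}

Let $W_1,\dots,W_m$ be strings and let $A[1..m]$ be an array of
word-size integers. A \emph{prefix RMQ} $(i,j,X)$ asks for an index in
$(i..j]$ that minimizes $A$ among those whose string has prefix $X$, if
there is one.

\begin{theorem}[\cite{KK24}]\label{thm:prmq}
  Let $\sigma<n^{1/7}$. Suppose that prefix RMQs on $\bigO(n/\log_\sigma
  n)$ strings of length $\bigO(\log_\sigma n)$ over $[0..\sigma)$ can be
  answered in time $t$ after preprocessing in time $P$. Then, after
  preprocessing the packed text in $\bigO(n/\log_\sigma n+P)$ time, the
  leftmost occurrence of any substring, given by its position and
  length, can be found in $\bigO(\log\log n+t)$ time.
\end{theorem}

We also use two deterministic structures with linear construction time:
range minimum queries (RMQ) in constant time~\cite{BF}, and predecessor
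search among sorted $\bigO(\log n)$-bit keys in $\bigO(\log\log n)$
time~\cite{FG}.

\begin{lemma}\label{lm:prmq}
  Prefix RMQs on $m\le n^{\bigO(1)}$ strings of $\bigO(\log n)$ bits can
  be answered in $\bigO(\log^{1/10}n)$ time after $\bigO((m+\sqrt n)\log
  n/L)$-time preprocessing.
\end{lemma}

\begin{proof}
  Extend the strings with zeros as needed. For each of the $\bigO(\log
  n/L)$ relevant multiples $d$ of $L$, we build the following in
  $\bigO(m+\sqrt n)$ time. Sort the indices by the pair consisting of the
  first $d$ bits of the string and the index, and build a predecessor
  structure on these pairs. Cut the sorted list into \emph{pages} of
  $2^{2L}$ entries. Give each entry a record holding the next $L$ bits
  of its string, its position in the page, and the rank of its $A$ value
  in the page. One radix sort gives all the ranks.

  Apply the first part of Lemma~\ref{lm:split} to each page, in
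  $\bigO(2^{2L})$ time per page. For each resulting $Q_Y$, build a
  predecessor structure on the first positions of its rows and an RMQ
  structure on the least ranks of its rows. Using lookups for the two
  boundary rows, we can then minimize over the records of $Q_Y$ in any
  range of positions in $\bigO(\log\log n)$ time. Finally, for each $Y$,
  build an RMQ structure over the pages, storing the least $A$ value in
  $Q_Y$ for each page. These structures have
  $\bigO(2^L(1+m/2^{2L}))$ entries in total.

  For a query, let $d$ be the largest multiple of $L$ not exceeding the
  number of bits of $X$. The indices in $(i..j]$ that match the first $d$
  bits of $X$ form a range of the sorted list, found by two predecessor
  searches. Extend the remaining bits of $X$ to the next multiple of
  $\kappa$ in all possible ways, obtaining at most $2^\kappa$ strings
  $Y$. For each of them, query the at most two partial pages and the
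  range of full pages. This takes $\bigO(2^\kappa\log\log
  n)=\bigO(\log^{1/10}n)$ time.
\end{proof}

\begin{theorem}\label{thm:lz-all}
  For every constant $\epsilon<1/4$, the LZ77 parsing of a packed text
  $T$ can be computed in $\bigO(n\log\sigma/(\sqrt{\log n}\,(\log\log
  n)^\epsilon))$ time.
\end{theorem}

\begin{proof}
  If $b>L$, we use a linear-time algorithm~\cite{CI}. Otherwise
  $\sigma<n^{1/7}$, and we combine Theorem~\ref{thm:prmq} with
  Lemma~\ref{lm:prmq}. The preprocessing takes $\bigO(nb/L)$ time. As
  in~\cite{KK24}, doubling and binary search find a phrase of length $x$
  with $\bigO(\log(2x))$ leftmost-occurrence queries. By concavity and
  $z=\bigO(n/\tau)$, there are $\bigO(z\log(2n/z))=\bigO((n/\tau)\log\log
  n)$ queries. At $\bigO(\log^{1/10}n)$ time each, they cost less than
  the bound for the preprocessing.
\end{proof}

\subsection{Counting Inversions}

An inversion of an array $A$ is a pair $i<j$ with $A[i]>A[j]$.

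\begin{theorem}\label{thm:inv}
  For every constant $\epsilon<1/4$, the inversions in an array of $n$
  integers of $\bigO(\log n)$ bits can be counted in $\bigO(n\sqrt{\log
  n}/(\log\log n)^\epsilon)$ time.
\end{theorem}

\begin{proof}
  Consider first $L$-bit integers. Their inversions correspond one to
  one to the pairs formed by a $1$ and a later $0$ in a string $B_Y$ of
  their binary wavelet tree. We build the tree by Lemma~\ref{lm:split}
  and count these pairs by lookups, in $\bigO(n)$ time.

  In general, cut the integers into $\bigO(\log n/L)$ digits of $L$ bits,
  most significant first. Let $D_t$ list the $t$-th digits after a stable
  sort by the first $t-1$ digits, and let $D_t'$ list them after a sort
  by the first $t$ digits. Pairs that differ in an earlier digit
  contribute equally to the inversions of $D_t$ and $D_t'$. The other
  pairs contribute nothing to $D_t'$. So the difference of the two counts
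  is the number of inversions of $A$ decided at digit $t$. Each digit
  takes $\bigO(n)$ time.
\end{proof}

\section{Concluding Remarks}

For the run-length BWT and the irreducible PLCP values, the time
$\bigO(n/\log_\sigma n+r)$ cannot be improved when the output is listed
run by run. For LZ77 we fall short of this bound by a factor of
$(\log\log n)^2$ in the second term. We also do not know how to extend
Section~\ref{sec:all} to the PLCP bitvector.

The main open question is whether the packed BWT and the LZ77 parsing
of every text can be computed in $\bigO(n/\log_\sigma n)$ time. For the
BWT this would give a linear-time algorithm for counting
inversions~\cite{KK19}. Our method cannot reach that bound: even a
linear-time transposition in Lemma~\ref{lm:transpose} would only raise
$\epsilon$ to $1/2$.

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{AHT} I.~Agol, J.~Hass, and W.~Thurston. The computational
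  complexity of knot genus and spanning area. \emph{Trans. Amer. Math.
  Soc.}, 358, 2006.

\bibitem{BGKS} M.~Babenko, P.~Gawrychowski, T.~Kociumaka, and
  T.~Starikovskaya. Wavelet trees meet suffix trees. In \emph{SODA}, 2015.

\bibitem{BF} M.~A. Bender and M.~Farach-Colton. The LCA problem
  revisited. In \emph{LATIN}, 2000.

\bibitem{Bluestein} L.~I. Bluestein. A linear filtering approach to the
  computation of discrete Fourier transform. \emph{IEEE Trans. Audio
  Electroacoust.}, 18, 1970.

\bibitem{BW} M.~Burrows and D.~J. Wheeler. A block-sorting lossless data
  compression algorithm. Technical Report 124, DEC, 1994.

\bibitem{CP} T.~M. Chan and M.~P\u{a}tra\c{s}cu. Counting inversions,
  offline orthogonal range counting, and related problems. In
  \emph{SODA}, 2010.

\bibitem{CI} M.~Crochemore and L.~Ilie. Computing longest previous factor
  in linear time and applications. \emph{Inf. Process. Lett.}, 106, 2008.

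\bibitem{Durbin} R.~Durbin. Efficient haplotype matching and storage
  using the positional Burrows--Wheeler transform (PBWT).
  \emph{Bioinformatics}, 30, 2014.

\bibitem{Ellert} J.~Ellert. Sublinear time Lempel-Ziv (LZ77)
  factorization. In \emph{SPIRE}, 2023.

\bibitem{EN} J.~Erickson and A.~Nayyeri. Tracing compressed curves in
  triangulated surfaces. \emph{Discrete Comput. Geom.}, 49, 2013.

\bibitem{FM} P.~Ferragina and G.~Manzini. Indexing compressed text.
  \emph{J. ACM}, 52, 2005.

\bibitem{FW} N.~J. Fine and H.~S. Wilf. Uniqueness theorems for periodic
  functions. \emph{Proc. Amer. Math. Soc.}, 16, 1965.

\bibitem{FG} J.~Fischer and P.~Gawrychowski. Alphabet-dependent string
  searching with wexponential search trees. In \emph{CPM}, 2015.

\bibitem{Fujimaru} H.~Fujimaru, G.~Navarro, F.~Olivares, J.~Radoszewski,
  G.~Romana, and C.~Urbina. Computing smallest suffixient arrays in
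  sublinear time. arXiv:2607.00204, 2026.

\bibitem{GNP} T.~Gagie, G.~Navarro, and N.~Prezza. On the approximation
  ratio of Lempel-Ziv parsing. In \emph{LATIN}, 2018.

\bibitem{rindex} T.~Gagie, G.~Navarro, and N.~Prezza. Fully functional
  suffix trees and optimal text searching in BWT-runs bounded space.
  \emph{J. ACM}, 67, 2020.

\bibitem{GGV} R.~Grossi, A.~Gupta, and J.~S. Vitter. High-order
  entropy-compressed text indexes. In \emph{SODA}, 2003.

\bibitem{GV} R.~Grossi and J.~S. Vitter. Compressed suffix arrays and
  suffix trees with applications to text indexing and string matching.
  \emph{SIAM J. Comput.}, 35, 2005.

\bibitem{HH} D.~Harvey and J.~van der Hoeven. Integer multiplication is
  at least as hard as matrix transposition. arXiv:2503.22848, 2025.

\bibitem{HPV} J.~Hopcroft, W.~Paul, and L.~Valiant. On time versus space
  and related problems. In \emph{FOCS}, 1975.

\bibitem{KMP} J.~K\"arkk\"ainen, G.~Manzini, and S.~J. Puglisi. Permuted
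  longest-common-prefix array. In \emph{CPM}, 2009.

\bibitem{KS} J.~K\"arkk\"ainen and P.~Sanders. Simple linear work suffix
  array construction. In \emph{ICALP}, 2003.

\bibitem{Kempa} D.~Kempa. Optimal construction of compressed indexes for
  highly repetitive texts. In \emph{SODA}, 2019.

\bibitem{KK19} D.~Kempa and T.~Kociumaka. String synchronizing sets:
  Sublinear-time BWT construction and optimal LCE data structure. In
  \emph{STOC}, 2019. arXiv:1904.04228.

\bibitem{KK20} D.~Kempa and T.~Kociumaka. Resolution of the
  Burrows-Wheeler transform conjecture. In \emph{FOCS}, 2020.
  arXiv:1910.10631.

\bibitem{KK23} D.~Kempa and T.~Kociumaka. Breaking the $O(n)$-barrier in
  the construction of compressed suffix arrays and suffix trees. In
  \emph{SODA}, 2023.

\bibitem{KK24} D.~Kempa and T.~Kociumaka. Lempel-Ziv (LZ77) factorization
  in sublinear time. In \emph{FOCS}, 2024. arXiv:2409.12146.

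\bibitem{KK25} D.~Kempa and T.~Kociumaka. On the hardness hierarchy for
  the $O(n\sqrt{\log n})$ complexity in the word RAM. In \emph{STOC},
  2025. arXiv:2503.21049.

\bibitem{KK26} D.~Kempa and T.~Kociumaka. Constant-time inverse suffix
  array queries in compact space and sublinear-time construction of
  suffix array indexes. arXiv:2608.19123, 2026.

\bibitem{LZ76} A.~Lempel and J.~Ziv. On the complexity of finite
  sequences. \emph{IEEE Trans. Inf. Theory}, 22, 1976.

\bibitem{LLL} B.~Li, Z.~Li, and S.~Liu. Undirected multiple-unicast
  network coding and faster external-memory integer sorting.
  arXiv:2610.20079, 2026.

\bibitem{MNN} J.~I. Munro, G.~Navarro, and Y.~Nekrich. Space-efficient
  construction of compressed indexes in deterministic linear time. In
  \emph{SODA}, 2017.

\bibitem{MNV} J.~I. Munro, Y.~Nekrich, and J.~S. Vitter. Fast
  construction of wavelet trees. \emph{Theor. Comput. Sci.}, 638, 2016.

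\bibitem{OAI1} OpenAI. Integer multiplication below $n\log n$. Preprint,
  \url{github.com/openai/math}, September 2026.

\bibitem{OAI2} OpenAI. Subsequent work giving multitape integer
  multiplication in time $n(\log n)^{1/2+o(1)}$, 2026. Cited as reported
  in~\cite[Section~2]{LLL}.

\bibitem{PP} A.~Policriti and N.~Prezza. From LZ77 to the run-length
  encoded Burrows-Wheeler transform, and back. arXiv:1702.01340, 2017.

\bibitem{Rauzy} G.~Rauzy. \'Echanges d'intervalles et transformations
  induites. \emph{Acta Arith.}, 34, 1979.

\bibitem{Sada} K.~Sadakane. Succinct representations of lcp information
  and improvements in the compressed suffix arrays. In \emph{SODA}, 2002.

\bibitem{LZ77} J.~Ziv and A.~Lempel. A universal algorithm for sequential
  data compression. \emph{IEEE Trans. Inf. Theory}, 23, 1977.

\bibitem{Zorich} A.~Zorich. Finite Gauss measure on the space of interval
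  exchange transformations. Lyapunov exponents. \emph{Ann. Inst.
  Fourier}, 46, 1996.

\end{thebibliography}

\end{document}
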